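\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,bottom=3cm,left=3cm,right=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\vare}{\varepsilon}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Breakdown of splashing two-fluid flows]{Breakdown of splashing flows for the two-fluid incompressible Euler equations with a light gas}
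\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A liquid in vacuum can form a splash singularity, but a smooth splash is known to be impossible once the vacuum is replaced by a gas. We show that the gas nevertheless cannot cushion a mirror-symmetric splash. If a solution of the free boundary Euler equations with surface tension has such a splash at time $T^*$, then for every small density ratio $\delta$ the two-fluid solution with the same data breaks down no later than $T^*+C\delta^{2/(d+6)}$. The result covers periodic gravity-capillary waves for $d=2$. For $d\ge3$ it covers the collision of two drops and the impact of a drop of arbitrary shape on a wall. The proof continues the vacuum solution through the splash on a covering space, and a stability estimate shows that a smooth two-fluid solution would have to follow it there.
\end{abstract}

\maketitle
\tableofcontents

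\section{Introduction}

This paper deals with the question whether a light surrounding gas can save a liquid from the splash that it would form in vacuum. A liquid of density $1$ occupies a moving region $\Omega(t)$ of the space $\X$, and a gas of density $\delta\in(0,1]$ fills $\Omega^-(t)=\X\setminus\overline{\Omega(t)}$. Both fluids are incompressible and inviscid, and the gas is in potential flow. With $\Gamma(t)=\partial\Omega(t)$, the density $\rho$, the velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{two}
\begin{cases}
\rho(\partial_tu+u\cdot\nabla u)+\nabla p=0,\quad \dive u=0, &\text{in }\X\setminus\Gamma(t),\\
u=\nabla\phi, &\text{in }\Omega^-(t),\\
V=u^+\cdot n=u^-\cdot n, &\text{on }\Gamma(t),\\
p^+-p^-=\sigma\kappa+g(1-\delta)x_d, &\text{on }\Gamma(t).
\end{cases}
\end{equation}
The signs $+$ and $-$ refer to the liquid and the gas, $n$ is the unit normal pointing out of the liquid, $V$ is the normal velocity of $\Gamma(t)$, and $\kappa=\dive_\Gamma n$. The surface tension $\sigma>0$ and the gravity $g\ge0$ are fixed, and the hydrostatic part has been removed from $p$. For $\delta=0$ one obtains the vacuum problem
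\begin{equation}\label{one}
\begin{cases}
\partial_tU+U\cdot\nabla U+\nabla q=0,\quad \dive U=0, &\text{in }\Omega^0(t),\\
V=U\cdot n,\quad q=\sigma\kappa+gx_d, &\text{on }\Gamma^0(t)=\partial\Omega^0(t).
\end{cases}
\end{equation}

A flow is called symmetric if it is invariant under the reflection $x_1\mapsto-x_1$. We treat symmetric flows in two geometries.
\begin{enumerate}[(A)]
\item \emph{Two drops.} Here $d\ge3$, $\X=\R^d$ and $g=0$. The liquid consists of a bounded domain with connected boundary, whose closure lies in $\{x_1>0\}$, and of its mirror image.
\item \emph{Periodic waves.} Here $d=2$, $\X=\mathbb T\times\R$ with $\mathbb T=\R/2\pi\mathbb Z$, and $g\ge0$. The interface is one closed curve winding around the cylinder, and the liquid lies below it.
\end{enumerate}
A \emph{symmetric splash} is a smooth symmetric solution of \eqref{one} whose interface first touches itself at a time $T^*$, at a single point of $\{x_1=0\}$ and with nonzero normal velocity. The precise formulation is Definition \ref{defsplash}. Our main result is the following.

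\begin{theorem}\label{main}
Let $(\Omega^0,U)$ be a symmetric splash in geometry {\rm(A)} or {\rm(B)}, with splash time $T^*$. Prescribe $\Omega(0)=\Omega^0(0)$ and $u^+(0)=U(0)$, and let $u^-(0)$ be the decaying potential flow with the same normal component. There are $\delta_0>0$ and $C>0$ such that, for $0<\delta\le\delta_0$, a symmetric classical solution of \eqref{two} with these data can exist on $[0,T]$ only if
\[
T\le T^*+C\delta^{\frac{2}{d+6}}.
\]
\end{theorem}

The breakdown is a loss of regularity and not merely a self-contact (Corollary \ref{blow}), and it persists under symmetric perturbations of the data (Theorem \ref{general}). By reflection, (A) also describes one drop hitting a rigid flat wall, with no symmetry assumption on the drop. A completely explicit example is a pair of equal round drops in $\R^3$ that approach each other head-on at any speed.

Splash singularities were discovered by Castro \emph{et al.} \cite{CCFGG13} for two-dimensional water waves. They separated the touching arcs by a square root and solved the equations in the transformed domain, and they included surface tension in \cite{CCFGG12}. Coutand and Shkoller \cite{CS14} treated three dimensions. For viscous flows, Castro \emph{et al.} \cite{CCFGG19} combined the square root with a stability estimate: the transformed solution is continued until its image overlaps itself, so that nearby embedded solutions cannot stay embedded. Hao and Yang \cite{HY} carried out this scheme for viscous MHD, and their paper is our starting point. Self-intersection for ideal MHD with surface tension is studied in \cite{LY}.

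For two fluids, system \eqref{two} is locally well posed \cite{Am,AM,CCS08,SZ}. On short time intervals its solutions converge to those of \eqref{one} as $\delta\to0$, by the work of Cheng, Coutand and Shkoller \cite{CCS10} and Pusateri \cite{Pu}. The splash does not survive this perturbation. Fefferman, Ionescu and Lie \cite{FIL}, and Coutand and Shkoller \cite{CS16}, proved in two dimensions that the interface cannot touch itself while it and one of the fluids remain smooth. See \cite{Bu,Hao} for related models and \cite{CEG} for stationary self-intersecting interfaces. These theorems leave open what takes the place of the splash. The gas film might keep the two parts of the liquid apart while the flow goes on smoothly, or the flow might become singular. Such air cushioning has been studied by asymptotic and numerical methods, for example in \cite{SLW}.

The closest rigorous work known to us is that of Coutand \cite{Co}. He proved breakdown for a small, symmetric, heavy drop which falls under gravity towards the bottom of a bounded planar container. His argument follows the center of mass of the drop and derives a differential inequality from Bernoulli's law on the container. We borrow this use of Bernoulli's law, which is related to the Kelvin impulse in bubble dynamics \cite{BE}. Theorem \ref{main} needs no container, no gravity, and no smallness of the shape or the velocity. It includes dimension three and the self-contact of a single interface, and it bounds the lifespan by the splash time.

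Two difficulties arise. First, no elliptic estimate in the gas is uniform as the film closes, so the two solutions can be compared only at the level of the energy. We use the tilt excess of Fischer and Hensel \cite{FH}. Their estimates rely on viscosity, which we replace by an exact cancellation and an interpolation inequality. Second, the vacuum velocity has two values at the splash point, and a small density does not by itself make the pressure in the film small. The proof runs as follows.

\begin{itemize}
\item As in \cite{CCFGG19,HY}, we cut the space through the splash point and pass to a cover. There the vacuum solution crosses the cut smoothly. The liquid of a symmetric two-fluid solution cannot cross it.
\item We compare the two solutions on the cover. The only term that is not controlled by the relative energy is the integral of the gas pressure over the cut, weighted by the rate at which the vacuum solution flows through it.
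\item By Bernoulli's law, this term is essentially a time derivative plus a term of favorable sign. The result is a Riccati inequality.
\item If the two-fluid solution lived much longer than $T^*$, the Riccati inequality would keep the relative energy small after $T^*$. The liquid would then follow the vacuum solution across the cut, which is impossible.
\end{itemize}

\begin{remark}
We prove only an upper bound for the lifespan. We do not determine the shape of the singularity, and we do not claim that the exponent is sharp. The symmetry is used in an essential way, and splashes without it remain open.
\end{remark}

Section \ref{sec2} fixes the class of solutions and the distances between interfaces. The cover is introduced in Section \ref{sec3}, and the gas potential is estimated on the cut in Section \ref{sec4}. Section \ref{sec5} contains the stability estimates, from which we deduce the breakdown in Section \ref{sec6}. The interpolation inequality is proved in the appendix.

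\section{Classical solutions and distances between interfaces}\label{sec2}

A \emph{classical solution} of \eqref{two} on $[0,T]$ has an embedded interface of class $C^2$ in space and time, $u^\pm,p^\pm\in C^1$ and $\phi\in C^2$ up to the interface, and the following behavior at infinity, uniformly in $t$. In (A), $\phi$ and $\partial_t\phi$ tend to zero. In (B), $\phi$ and $\partial_t\phi$ are bounded, while $u^+$, its first derivatives and $\nabla p^+$ decay exponentially. The liquid may have vorticity.

Since $\phi$ and $\partial_t\phi$ are harmonic, they are $O(|x|^{2-d})$ with gradients $O(|x|^{1-d})$ in (A), and their gradients decay exponentially in (B). Hence the integrations by parts below produce no terms at infinity. After adding a function of time to $p^\pm$, Bernoulli's law reads
\begin{equation}\label{bern}
p^-=-\delta\big(\partial_t\phi+\tfrac12|\nabla\phi|^2\big).
\end{equation}
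For the vacuum solution, \emph{smooth} means of class $C^k$ in space and time for a sufficiently large fixed $k$. In (B) it includes exponential decay of $U$, $\nabla q$ and their derivatives.

Let $\chi$ and $\chi^0$ be the indicator functions of $\Omega$ and $\Omega^0$. The energy
\[
E=\frac12\int_\X\rho|u|^2+\sigma|\Gamma|+g(1-\delta)\int_\X(\chi-\mathbf 1_{\{x_d<0\}})x_d
\]
is conserved, and its three terms are nonnegative. We fix a number $E_0$ and consider only symmetric classical solutions with
\begin{equation}\label{standing}
E\le E_0,\qquad \|\chi(0)-\chi^0(0)\|_{L^1}\le1.
\end{equation}
Then $|\Gamma(t)|\le E_0/\sigma$. In (B) the mean level of $\Gamma(t)$ is conserved, so $\Gamma(t)$ and $\Gamma^0(t)$ stay in a fixed strip $\{|x_2|<L\}$. The constants $c,C>0$ may depend on the vacuum solution, $\sigma$, $g$ and $E_0$, but never on $\delta$ or on the two-fluid solution.

We compare domains in a flat manifold $M$, which will be $\R^d$, $\mathbb T\times\R$, or the double cover of Section \ref{sec3}. Let $s$ be the signed distance to $\Gamma^0$, positive outside $\Omega^0$. Choose $r_0\le\frac12$ such that $\Gamma^0$ has a tubular neighborhood of radius $3r_0$ in $M$, and put $\bar s=\min(|s|,r_0)$. Let $\zeta\in C_c^\infty(-2r_0,2r_0)$ be even and nonincreasing in $|s|$, with $\zeta(s)=1-s^2$ for $|s|\le r_0$. We set $\xi=\zeta(s)\nabla s$ and $\varphi=\chi-\chi^0$, and define
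\[
\cT=\int_\Gamma(1-\xi\cdot n),\qquad \cV=\int_M|\varphi|\,\bar s,\qquad m=\|\varphi\|_*,
\]
where $\|f\|_*=\sup\{\int f\psi:\psi\in C_c^1,\ |\psi|\le1,\ |\nabla\psi|\le1\}$. The identity $2(1-\xi\cdot n)=|n-\xi|^2+1-|\xi|^2$ and the divergence theorem give
\begin{equation}\label{tilt}
1-\xi\cdot n\ge\tfrac12\big(|n-\xi|^2+\bar s^2\big),\qquad |\Gamma|-|\Gamma^0|=\cT+\int_M\varphi\dive\xi.
\end{equation}
Since $\|\varphi\|_{L^1}\le C\lambda+\cV/\lambda$ for $0<\lambda\le r_0$, we have
\begin{equation}\label{L1}
m\le\|\varphi\|_{L^1}\le C(\cV^{1/2}+\cV).
\end{equation}
In (B), if $\bar s=\lambda$ at a point of $\Gamma$, then $\bar s\ge\lambda/2$ on an arc of length $\lambda$. Therefore
\begin{equation}\label{haus}
\max_\Gamma\bar s\le2\cT^{1/3}\qquad\text{if }d=2.
\end{equation}

The next lemma is proved in the appendix.

\begin{lemma}\label{interp}
Assume that $|\Gamma|\le E_0/\sigma$ and that $\varphi$ has compact support. If $M$ is the double cover, assume also that $\Gamma$ and the support of $\varphi$ lie in $\{|s|\le r_0\}$. Then, for every $\eta>0$,
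\[
\cV\le\eta\,\cT+C_\eta m^2.
\]
The constant is uniform when $\Gamma^0$ ranges over a compact smooth family.
\end{lemma}

\section{Unfolding of the splash}\label{sec3}

We define a cut $\Sigma\subset\{x_1=0\}$, a cut domain $D$, and a flat manifold $M\supset D$.

In (A), let $\Sigma=\{x_1=0\}$, $D=\{x_1>0\}$ and $M=\R^d$. In effect each drop receives its own copy of $\R^d$. By symmetry we keep only the right drop, and from now on $\Omega$, $\Gamma$, $\Omega^0$ and $\Gamma^0$ refer to it.

In (B), write $z=x_1+ix_2$ and take a point $\alpha=i\alpha_2$, which will lie in the pocket enclosed by the splash. Let $\Sigma=\{x_1=0,\ x_2\ge\alpha_2\}$ and $D=\X\setminus\Sigma$. The principal branch of
\[
P(z)=\sqrt{e^{\alpha_2}-e^{-iz}}
\]
maps $D$ conformally onto $\{\operatorname{Re}\tilde z>0\}\setminus\{e^{\alpha_2/2}\}$. Its inverse $\tilde z\mapsto i\log(e^{\alpha_2}-\tilde z^2)$ extends to a double covering of $\X\setminus\{\alpha\}$ by
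\[
M=\mathbb C\setminus\{0,\pm e^{\alpha_2/2}\}.
\]
We give $M$ the flat metric pulled back from $\X$ and identify $D$ with $P(D)$. The equations keep their form on $M$. The boundary $\partial D$ in $M$ consists of two copies of $\Sigma\setminus\{\alpha\}$.

In both cases $\nu$ denotes the outer unit normal of $D$. If a symmetric solution of \eqref{two} satisfies $\overline{\Omega(t)}\subset D$, then $\partial D$ lies in the gas and
\begin{equation}\label{slip}
u\cdot\nu=0\quad\text{on }\partial D.
\end{equation}
In (A) the inclusion always holds, because two disjoint mirror images cannot meet the mirror.

\begin{definition}\label{defsplash}
A smooth symmetric solution of \eqref{one}, with embedded interface for $0\le t<T^*$, is a \emph{symmetric splash} if the following holds for some $\tau_0\in(0,T^*)$ and, in (B), for some $\alpha$.
\begin{enumerate}[(i)]
\item $\overline{\Omega^0(t)}\subset D$ for $T^*-\tau_0\le t<T^*$, and the solution continues as a smooth solution in $M$ up to the time $T^*+\tau_0$.
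\item The interface $\Gamma^*=\Gamma^0(T^*)$ meets $\partial D$ only over a single point of $\Sigma$, and $U\cdot\nu>0$ there.
\end{enumerate}
\end{definition}

\begin{remark}
In (A), condition (i) only says that the right drop, taken alone, stays smooth a little beyond $T^*$. The unit ball centered at $(1+\ell-c_0t)e_1$, with $\ell,c_0>0$, $U=-c_0e_1$ and $q=\sigma(d-1)$, is an example with $T^*=\ell/c_0$. In (B), the continuation is supplied by the local existence theorem in the transformed domain \cite[Section IV]{CCFGG12}. For $k\ge3$, it gives an irrotational solution starting from a splash curve of class $H^{k+2}$ with vorticity amplitude in $H^{k+1/2}$, and the solution keeps this regularity. Applying it in both time directions to symmetric data, such as the explicit data in Section III of that paper, yields symmetric splashes.
\end{remark}

We extend $U$ from $\overline{\Omega^0(t)}$ to a smooth divergence-free field on $M$, and $q$ to a smooth function on $M$. Both are taken to vanish outside a bounded distance from $\Omega^0(t)$. In (A) this is the standard extension across a connected boundary. In (B) we write $U=\nabla^\perp\Psi$ and extend the stream function, which is single-valued because $U$ decays, so that it vanishes near the branch point. We put
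\[
b=U\cdot\nu\quad\text{on }\partial D.
\]

\section{Estimates on the cut}\label{sec4}

We need $b$ to be nonnegative wherever the liquid can come close to the cut. For $d\ge3$ a thin filament of liquid has little area and could go anywhere. We therefore modify the extension so that $b\ge0$ on the whole plane, and supply the flux from infinity.

In (A) we write $x=(x_1,y)$ and place the splash point at the origin. For a large $R$, let $\beta(y)$ be smooth, radial and nonincreasing, with $\beta=1$ for $|y|\le R$ and $\beta=0$ for $|y|\ge2R$.

\begin{lemma}\label{ext}
In {\rm(A)}, for all small $\tau>0$ and all large $R$, the velocity has a smooth divergence-free extension $U$ to $[0,T^*+\tau]\times\R^d$ such that $U$ and its derivatives are $O((1+|x|)^{1-d})$ and
\[
c\beta\le b\le C\beta,\qquad |\partial_tb|\le C\beta.
\]
\end{lemma}

\begin{proof}
Let $U^0$ be a compactly supported extension, and take $R$ so large that its support lies in $\{|x|<R\}$. By Definition \ref{defsplash} (ii), there is $r<R/2$ such that, for small $\tau$,
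\[
U^0\cdot\nu\ge c\qquad\text{for }x_1=0,\quad |y|\le2r,\quad |t-T^*|\le\tau.
\]
For small $\tau$, the compact set $K=\bigcup_{t\le T^*+\tau}\overline{\Omega^0(t)}$ meets $\Sigma$ only in $\{|y|<r\}$. Put $\langle y\rangle=(1+|y|^2)^{1/2}$. By compactness there is $\epsilon_0>0$ such that the set $\mathcal C=\{|x_1|\le\epsilon_0\langle y\rangle\}$ satisfies
\[
K\cap\mathcal C\subset\{|y|<r\},\qquad \overline{\Omega^0(t)}\cap\mathcal C=\emptyset\quad\text{for }t\le T^*-\tau/2.
\]

We use three smooth cutoffs with values in $[0,1]$. The radial function $\omega(y)$ equals $1$ for $|y|\le r$ and $0$ for $|y|\ge2r$. The function $\theta(t)$ equals $0$ for $t\le T^*-\tau$ and $1$ for $t\ge T^*-\tau/2$. The function $\gamma(x)=\gamma_0(x_1/\langle y\rangle)$ is supported in $\mathcal C$ and equals $1$ near $\Sigma$. Set $f=\beta(1-\theta\omega)$ and
\[
F=\frac{y}{|y|^{d-1}}\int_0^{|y|}f(t,\varrho)\varrho^{d-2}\,d\varrho,\qquad W=\big(-\dive_y(\gamma F),\ (\partial_1\gamma)F\big).
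\]
Then $\dive W=0$, $W\cdot\nu=\dive_yF=f$ on $\Sigma$, and $W$ has the required decay. Moreover, $W=0$ on $\overline{\Omega^0(t)}$. For $t\le T^*-\tau/2$ this holds because $W$ is supported in $\mathcal C$. For later times we use in addition that $F=0$ on $\{|y|\le r\}$.

Take $U=U^0+\lambda W$ with $\lambda=1+\sup|U^0|$. Where $\theta\omega>0$, we have $b\ge U^0\cdot\nu\ge c$. Elsewhere $f=\beta$, and so $b\ge\beta$. The upper bounds are clear.
\end{proof}

In (A) we use this extension from now on. In (B), let $N_r$ be the $r$-neighborhood of $\Gamma^*$ in $M$, and let $r_0$ be admissible for all $\Gamma^0(t)$ with $|t-T^*|\le\tau_0$. By Definition \ref{defsplash} (ii), we can fix $r<r_0/2$ such that, for all small $\tau$ and $|t-T^*|\le\tau$,
\begin{equation}\label{radius}
b\ge c\quad\text{on }I:=\partial D\cap N_{2r},\qquad \operatorname{dist}_{\rm Hausdorff}(\Gamma^0(t),\Gamma^*)<r/2.
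\end{equation}
We measure the gas velocity on the cut by
\[
Q^2=\int_\Sigma\beta|\nabla\phi|^2\quad\text{in (A)},\qquad Q^2=\int_I|\nabla\phi|^2\quad\text{in (B)},
\]
and we abbreviate $\|\nabla\phi\|=\|\nabla\phi\|_{L^2(D\setminus\overline\Omega)}$.

\begin{lemma}\label{wall}
In {\rm(A)}, let $R$ be large depending on $E_0/\sigma$. In {\rm(B)}, assume that $|t-T^*|\le\tau$, $\overline{\Omega(t)}\subset D$ and $\Gamma(t)\subset N_r$. Then
\begin{align}
\int_{\partial D}b|\nabla\phi|^2&\ge cQ^2-C\|\nabla\phi\|^2,\label{w1}\\
\Big|\int_{\partial D}b\phi\Big|+\Big|\int_{\partial D}\partial_tb\,\phi\Big|&\le C(Q+\|\nabla\phi\|).\label{w2}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Case (A).} Inequality \eqref{w1} follows from Lemma \ref{ext}. For \eqref{w2} it suffices to bound $\int_\Sigma\beta|\phi|$. Let $B_\varrho=\{y:|y|<\varrho\}$, and consider the rays
\[
x(\lambda,y)=((\lambda-1)R,\lambda y),\qquad \lambda\ge1,\quad y\in B_R.
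\]
On the cone which they fill, the projection $x\mapsto y$ has a differential of norm at most $\sqrt2$. Hence the set of $y$ whose ray meets $\Gamma$ has measure at most $2^{(d-1)/2}E_0/\sigma$. We choose $R$ so large that this is at most $|B_R|/2$.

Let $S\subset B_R$ be the set of the remaining points. Their rays lie in the gas, and $\phi$ vanishes at infinity. Since $dx=R\lambda^{d-1}d\lambda\,dy$, integration along the rays gives
\[
\int_S|\phi|\le C\int_S\int_1^\infty|\nabla\phi|\,d\lambda\,dy\le C\|\nabla\phi\|\Big(\int_1^\infty\lambda^{1-d}d\lambda\Big)^{1/2}\le C\|\nabla\phi\|,
\]
where we used $d\ge3$. As $|S|\ge|B_R|/2$, Poincar\'e's inequality on $\Sigma$ yields
\[
\int_{B_\varrho}|\phi|\le C\int_{B_\varrho}|\nabla\phi|+C\|\nabla\phi\|,\qquad R\le\varrho\le2R.
\]
Integrating against $-\beta'(\varrho)\,d\varrho$, we obtain $\int\beta|\phi|\le C\int\beta|\nabla\phi|+C\|\nabla\phi\|\le C(Q+\|\nabla\phi\|)$.

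\textbf{Case (B).} Let $z\in\partial D\setminus I$. By symmetry, both lifts of the corresponding point of $\Sigma$ lie outside $N_{2r}$. The disc of radius $r$ around that point in $\X$ contains no liquid. Otherwise it would contain liquid off the axis, and a segment shorter than $r$ would join one of the two lifts to $\Gamma(t)\subset N_r$. The mean value property now gives
\begin{equation}\label{far}
|\nabla\phi|\le C\|\nabla\phi\|\quad\text{on }\partial D\setminus I.
\end{equation}
Together with \eqref{radius}, this proves \eqref{w1}. On each copy of $\Sigma$ we have $b=\pm\partial_2\Psi$, and $\Psi$ has compact support there. Integrating by parts, we bound the left side of \eqref{w2} by $\int_{\partial D}(|\Psi|+|\partial_t\Psi|)|\nabla\phi|$. Another use of \eqref{far} finishes the proof.
\end{proof}

\section{Stability estimates}\label{sec5}

We apply the computations of this section in two settings. One is the pair $(M,D)$ of Section \ref{sec3}. The other is $M=D=\X$ in (B), on a time interval that ends before $T^*$. In the second setting $\partial D$ is empty, and $U,q$ are extended to $\X$. We write $v=u-U$, $D_t=\partial_t+U\cdot\nabla$ and
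\[
\cF=\int_D\rho|v|^2+\cT+\cV.
\]

\begin{lemma}\label{identity}
Assume that $\overline{\Omega(t)}\subset D$. Let $Z$ be a smooth divergence-free field on $\overline D$ that decays like $U$. Then
\begin{align*}
\frac d{dt}\Big(\frac12\int_D\rho|u-Z|^2+\sigma|\Gamma|\Big)={}&-\int_D\rho(u-Z)\cdot(\partial_tZ+u\cdot\nabla Z)+\sigma\int_\Gamma\dive_\Gamma Z\\
&-g(1-\delta)\int_\Omega(u-Z)_d+\int_{\partial D}p\,Z\cdot\nu.
\end{align*}
Moreover, $|g\int_\Omega(u-Z)_d|\le C(1+\|Z\|_{L^2(\Omega)})$.
\end{lemma}

\begin{proof}
We multiply $\rho(\partial_t+u\cdot\nabla)(u-Z)=-\nabla p-\rho(\partial_tZ+u\cdot\nabla Z)$ by $u-Z$ and integrate over each phase. By \eqref{two} and \eqref{slip}, the pressure contributes
\[
-\int_\Gamma\big(\sigma\kappa+g(1-\delta)x_d\big)(u-Z)\cdot n+\int_{\partial D}p\,Z\cdot\nu.
\]
The identity follows from $\int_\Gamma\kappa\,u\cdot n=\frac d{dt}|\Gamma|$, $\int_\Gamma\kappa Z\cdot n=\int_\Gamma\dive_\Gamma Z$ and the divergence theorem. The last assertion concerns only (B). There the flux of $u-Z$ through each horizontal circle below $x_2=-L$ is zero. The integral thus reduces to $\Omega\cap\{x_2>-L\}$, where the energy controls it.
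\end{proof}

\begin{proposition}\label{relative}
Assume that $\overline{\Omega(t)}\subset D$ and that the hypotheses of Lemma \ref{interp} hold for $t\in[t_1,t_2]$. Then, on this interval,
\[
c\cF(t)\le C\Big(\cF(t_1)+\delta+\int_{t_1}^t\cF\Big)+\int_{t_1}^t\int_{\partial D}pb.
\]
\end{proposition}

\begin{proof}
Put $\Pi=q-gx_d$, so that $\Pi=\sigma\kappa$ on $\Gamma^0$, and define
\[
\cE=\frac12\int_D\rho|v|^2+\sigma(|\Gamma|-|\Gamma^0|)-\int_M\varphi\Pi.
\]

\textbf{Part 1. Coercivity.} The function $\sigma\dive\xi-\Pi$ vanishes on $\Gamma^0$, so it is $O(\bar s)$ on the support of $\varphi$. By \eqref{tilt},
\[
\cE=\frac12\int_D\rho|v|^2+\sigma\cT+O(\cV).
\]
Lemma \ref{interp} with a small $\eta$ then gives
\begin{equation}\label{coercive}
c\cF-Cm^2\le\cE\le C\cF.
\end{equation}

\textbf{Part 2. The time derivative.} For a $C^1$ function $\psi$, the transport theorem yields
\begin{equation}\label{transport}
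\frac d{dt}\int_M\varphi\psi=\int_M\varphi D_t\psi+\int_\Omega v\cdot\nabla\psi.
\end{equation}
We apply this to $\psi=\Pi$, and Lemma \ref{identity} to $Z=U$. The two terms $\int_\Omega v\cdot\nabla\Pi$ cancel, and we are left with
\begin{align*}
\cE'={}&-\int_D\rho\,v\cdot(v\cdot\nabla U)-\int_\Omega v\cdot(D_tU+\nabla q)-\delta\int_{D\setminus\overline\Omega}v\cdot D_tU\\
&+g\delta\int_\Omega v_d+\cR+\int_{\partial D}pb,
\end{align*}
where
\[
\cR=\sigma\int_\Gamma\dive_\Gamma U-\sigma\int_{\Gamma^0}\dive_{\Gamma^0}U-\int_M\varphi D_t\Pi.
\]
The field $D_tU+\nabla q$ vanishes on $\Omega^0$ and is $O(\bar s)$ elsewhere. Hence the second term is at most $C\|v\|_{L^2(\Omega)}\cV^{1/2}$. Since $D_tU\in L^2$, the first four terms together are at most $C(\cF+\delta)$.

\textbf{Part 3. The remainder $\cR$.} Let $A=\nabla U$ and $Y=-(A+A^\top)\xi+(\xi\cdot A\xi)\xi$. Since $\dive U=0$, we have on any hypersurface
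\[
\dive_\Gamma U=-n\cdot An=Y\cdot n-(n-\xi)\cdot A(n-\xi)+(\xi\cdot A\xi)(1-\xi\cdot n).
\]
The last two terms are $O(1-\xi\cdot n)$ by \eqref{tilt}, and they vanish on $\Gamma^0$. Thus
\begin{equation}\label{R}
\cR=\int_M\varphi(\sigma\dive Y-D_t\Pi)+O(\cT).
\end{equation}

We claim that $\sigma\dive Y=D_t\Pi$ on $\Gamma^0$. Fix a time $t'$ and a smooth function $h$ on $\Gamma^0(t')$. Let $\Omega_\epsilon(t)$ be the domain transported by $U$ whose boundary at time $t'$ is the normal graph of $\epsilon h$. Put
\[
J(\epsilon,t)=\sigma(|\partial\Omega_\epsilon|-|\Gamma^0|)-\int_M(\mathbf 1_{\Omega_\epsilon}-\chi^0)\Pi.
\]
Because $\Pi=\sigma\kappa$ on $\Gamma^0$, both $J$ and $\partial_\epsilon J$ vanish at $\epsilon=0$ for every $t$. So $\partial_tJ=O(\epsilon^2)$. On the other hand, $\partial_tJ$ is the expression $\cR$ formed with $\Omega_\epsilon$ in place of $\Omega$. By \eqref{R}, its value at time $t'$ is
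\[
\epsilon\int_{\Gamma^0}h(\sigma\dive Y-D_t\Pi)+O(\epsilon^2).
\]
Since $h$ is arbitrary, the claim follows. Now \eqref{R} gives $|\cR|\le C(\cT+\cV)$, and therefore
\begin{equation}\label{dE}
\cE'\le C(\cF+\delta)+\int_{\partial D}pb.
\end{equation}

\textbf{Part 4. The weak norm.} Take a test function $\psi$ in the definition of $m(t)$. In (B) we cut it off outside $\{|x_2|<L+1\}$, which costs only a constant factor. Transport $\psi$ backward in time by $U$. Its $C^1$ norm stays bounded, and so does the volume of $\Omega\cap\operatorname{supp}\psi$. By \eqref{transport},
\[
m(t)\le Cm(t_1)+C\int_{t_1}^t\|v\|_{L^2(\Omega)}.
\]
Since $\cV\le C$ by \eqref{standing}, we conclude from \eqref{L1} that $m(t)^2\le C\cF(t_1)+C\int_{t_1}^t\cF$. This bound, \eqref{coercive} and the integral of \eqref{dE} prove the proposition.
\end{proof}

From now on we assume, for a small number $\vare$, that
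\begin{equation}\label{data}
\delta\le\vare,\qquad \cF(0)\le\vare,\qquad\text{and in (A) also}\quad \delta Q(0)\le\vare.
\end{equation}
In (B), $\cF(0)$ is computed on $\X$. Proposition \ref{relative} with $M=D=\X$ and Gronwall's inequality show that, for every fixed $t_0<T^*$,
\begin{equation}\label{early}
\cF\le C(t_0)\vare\quad\text{on }[0,t_0]\quad\text{in (B)},
\end{equation}
as long as the solution exists.

In (B) it remains to exclude that a thin jet of liquid runs along the axis into the cut. The next argument does not use the pressure on the cut.

\begin{lemma}\label{confine}
In {\rm(B)} there is $\tau>0$ such that, with $t_0=T^*-\tau$ and for all small $\vare$, the following holds. If the solution exists on $[0,T]$ with $t_0\le T\le T^*+\tau$, then for $t\in[t_0,T]$ we have $\overline{\Omega(t)}\subset D$, $\Gamma(t)\subset N_r$, and $\varphi(t)=0$ outside $N_r$.
\end{lemma}

\begin{proof}
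Let $\xi^*$ and $\cT^*$ be defined with respect to the fixed curve $\Gamma^*\subset M$, and put $\eta=\sigma r^3/16$. By \eqref{haus}, the inequality $\sigma\cT^*\le\eta$ implies $\Gamma\subset N_r$.

We first approximate $U(T^*)$ by a field that is single-valued on $\X$. Points have zero capacity in the plane. We can therefore multiply $\Psi(T^*)$ by a logarithmic cutoff, vanishing near the two points of $\Gamma^*\cap\partial D$, with an arbitrarily small change of its gradient in $L^2(\Omega^0(T^*))$. A second cutoff, which changes nothing on $\Omega^0(T^*)$, makes the product vanish near $\partial D$ and outside $D$. It then extends by zero across $\Sigma$. Its orthogonal gradient is a smooth, time-independent, divergence-free field $Z$ on $\X$, and we may arrange that
\[
\|U(T^*)-Z\|^2_{L^2(\Omega^0(T^*))}\le\eta/4.
\]

As long as $\overline{\Omega(t)}\subset D$, define
\[
\cH=\frac12\int_\X\rho|u-Z|^2+\sigma\cT^*=\frac12\int_\X\rho|u-Z|^2+\sigma|\Gamma|-\sigma\int_\Omega\dive\xi^*.
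\]
The derivative of $\int_\Omega\dive\xi^*$ is $\int_\Omega u\cdot\nabla\dive\xi^*$. Hence Lemma \ref{identity}, applied on $\X$, and the energy bound give $|\cH'|\le C_Z$, with a constant independent of $\tau$ and $\vare$.

Let $\cH^0(t)$ be the same quantity for the vacuum solution. It is continuous, and $\cH^0(T^*)\le\eta/8$. We choose $\tau$ so small that \eqref{radius} holds, $\cH^0(t_0)\le\eta/4$ and $2\tau C_Z\le\eta/2$.

By \eqref{early} and \eqref{haus}, the curve $\Gamma(t_0)$ lies within $C\vare^{1/3}$ of $\Gamma^0(t_0)$, and $\varphi(t_0)$ vanishes at larger distances. For small $\vare$ the assertions therefore hold at $t_0$. By \eqref{early}, \eqref{tilt} and \eqref{L1}, we also have $\cH(t_0)\le\cH^0(t_0)+\eta/4$ for small $\vare$. It follows that $\cH\le\eta$, and thus $\Gamma(t)\subset N_r$, as long as $\overline{\Omega(t)}\subset D$.

Suppose that $\Gamma(t)$ reaches $\Sigma$ for the first time at $t_1\le T$, at a point $x$. Then $x\ne\alpha$, because $N_r$ stays away from the branch point. The trajectory of $u^+$ through $(t_1,x)$ lies on the interface. It coincides with its mirror image, so it also lies on the axis. Hence it belongs to $\Gamma(t)\cap\Sigma$ for $t$ slightly less than $t_1$, a contradiction. Finally, neither interface leaves $N_r$, so $\varphi$ remains zero outside $N_r$.
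\end{proof}

We now fix $\tau$ as in Lemma \ref{ext} or Lemma \ref{confine}, and we set $t_0=0$ in (A) and $t_0=T^*-\tau$ in (B). In the rest of the paper $\cF(t)$, for $t\ge t_0$, is computed on the pair $(M,D)$ of Section \ref{sec3}.

\begin{theorem}\label{stability}
Assume \eqref{standing} and \eqref{data} with $\vare$ small, and let the solution exist on $[0,T]$ with $t_0\le T\le T^*+\tau$. Then, for $t\in[t_0,T]$,
\begin{equation}\label{key}
\cF(t)+\delta\int_{t_0}^tQ^2\le C\Big(\vare+\delta Q(t)+\int_{t_0}^t\cF\Big).
\end{equation}
\end{theorem}

\begin{proof}
We shall use repeatedly that
\begin{equation}\label{gas}
\delta\|\nabla\phi\|^2\le2\cF+C\delta.
\end{equation}
We first check that
\begin{equation}\label{start}
\cF(t_0)+\delta Q(t_0)\le C\vare.
\end{equation}
In (A) this is \eqref{data}. In (B), the curve $\Gamma(t_0)$ and the support of $\varphi(t_0)$ lie in a thin neighborhood of $\Gamma^0(t_0)$ inside $D$. Thus $\cT$ and $\cV$ have the same values on $\X$ and on $M$. The two extensions of $U$ differ by $O(\bar s)$ in the liquid and by a bounded amount in $L^2(D)$. Hence \eqref{early} gives $\cF(t_0)\le C\vare$. The liquid is at a fixed distance from $\Sigma$ at time $t_0$, so the mean value property gives $Q(t_0)\le C\|\nabla\phi(t_0)\|$. With \eqref{gas}, this proves \eqref{start}.

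Proposition \ref{relative} and Lemma \ref{wall} apply on $[t_0,T]$; in (B) this follows from Lemma \ref{confine} and \eqref{radius}. By Bernoulli's law \eqref{bern},
\[
\int_{\partial D}pb=-\delta\frac d{dt}\int_{\partial D}b\phi+\delta\int_{\partial D}\partial_tb\,\phi-\frac\delta2\int_{\partial D}b|\nabla\phi|^2.
\]
We integrate in time and use \eqref{w1}, \eqref{w2}, \eqref{gas}, \eqref{start} and Young's inequality. The result is
\[
\int_{t_0}^t\int_{\partial D}pb\le-c\delta\int_{t_0}^tQ^2+C\Big(\vare+\delta Q(t)+\delta\|\nabla\phi(t)\|+\int_{t_0}^t\cF\Big).
\]
By \eqref{gas}, $\delta\|\nabla\phi(t)\|\le\eta\cF(t)+C_\eta\delta$ for every $\eta>0$. Inserting these bounds into Proposition \ref{relative} and taking $\eta$ small, we obtain \eqref{key}.
\end{proof}

\section{Formation of the singularity}\label{sec6}

The term $\delta Q(t)$ in \eqref{key} cannot be absorbed at a fixed time. We control it by using that the solution still exists at a later time.

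\begin{theorem}\label{general}
Let a symmetric splash in geometry {\rm(A)} or {\rm(B)} and a number $E_0$ be given. There are $\vare_0>0$ and $C>0$ with the following property. If a symmetric classical solution of \eqref{two} on $[0,T]$ satisfies \eqref{standing} and \eqref{data} with $\vare\le\vare_0$, then
\[
T\le T^*+C\vare^{\frac2{d+6}}.
\]
\end{theorem}

\begin{proof}
Suppose that the solution exists up to $T_1=T^*+2a$, where $0<2a\le\tau$. We estimate $\int\cF$ from above and from below.

\textbf{Upper bound.} Put $\Phi(t)=\int_{t_0}^t\cF$ and $G(t)=\int_{t_0}^tQ^2$. By \eqref{key}, $\Phi'\le C(\vare+\delta Q+\Phi)$. Gronwall's inequality and the Cauchy--Schwarz inequality give
\begin{equation}\label{Phi}
\Phi\le C(\vare+\delta G^{1/2}).
\end{equation}
Returning to \eqref{key}, we find $G\le C(\vare/\delta+Q+G^{1/2})$. Since $\vare/\delta\ge1$, this implies
\[
G\le C_1\big(\vare/\delta+(G')^{1/2}\big).
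\]
If $G(t)\ge2C_1\vare/\delta$ at some $t<T_1$, then $G'\ge G^2/(4C_1^2)$ on $[t,T_1]$. As $G(T_1)$ is finite, it follows that $G(t)\le4C_1^2/(T_1-t)$. In either case,
\[
G(t)\le C\Big(\frac\vare\delta+\frac1{T_1-t}\Big).
\]
We insert this into \eqref{Phi} at $t=T^*+a$ and use $\delta\le\vare$, to obtain
\begin{equation}\label{upper}
\int_{T^*}^{T^*+a}\cF\le C\vare a^{-1/2}.
\end{equation}

\textbf{Lower bound.} Follow a particle of the vacuum solution that lies on $\Gamma^*\cap\partial D$ at time $T^*$. Near this point $\partial D$ is a hyperplane in flat coordinates. By Definition \ref{defsplash} (ii), at a time $t\in(T^*,T^*+\tau]$ the particle lies beyond that hyperplane by at least $h=c(t-T^*)$. Here we may assume that $\tau$ was chosen small.

The domain $\Omega^0(t)$ contains a ball of a fixed small radius that is tangent to $\Gamma^0(t)$ at the particle. Shrink its radius by $h/2$, keeping the center. The smaller ball still extends beyond $\partial D$ by at least $h/2$, so its part outside $D$ has volume at least $ch^{(d+1)/2}$. On this part $\bar s\ge h/2$, and $\varphi=-1$ because $\Omega(t)\subset D$. Consequently
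\[
\cF(t)\ge\cV(t)\ge c(t-T^*)^{\frac{d+3}2},\qquad \int_{T^*}^{T^*+a}\cF\ge ca^{\frac{d+5}2}.
\]

Comparison with \eqref{upper} gives $a^{(d+6)/2}\le C\vare$. For small $\vare_0$ this excludes $2a=\tau$, so $T<T^*+\tau$. If $T>T^*$, we take $2a=T-T^*$ and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The initial interface and the initial velocities do not depend on $\delta$. Thus \eqref{standing} holds with one $E_0$ for all $\delta\le1$. At $t=0$ we have $\cT=\cV=0$, and $v=0$ in the liquid, so $\cF(0)\le C\delta$. In (A) we also have $Q(0)\le C$. We may therefore apply Theorem \ref{general} with $\vare=C\delta$.
\end{proof}

We end by showing that regularity is lost. Let $\mathcal N_k(t)$ be the sum of the $C^k$ norms of the second fundamental form of $\Gamma(t)$, of $u^+$ and of $u^-$. Only here do we use the local theory for \eqref{two}, namely \cite{SZ} in (A) and \cite{Am} in (B) for an irrotational liquid. We use it in the following form. For sufficiently smooth data with an embedded interface there is a classical solution, unique in its Sobolev class. For some $k\ge1$, this solution can be continued as long as $\mathcal N_k(t)$ and the arc-chord constant of the whole interface remain bounded. By uniqueness, symmetric data give a symmetric solution.

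\begin{corollary}\label{blow}
In the setting of Theorem \ref{main}, with an irrotational liquid in {\rm(B)}, let $[0,T_\delta)$ be the maximal interval of existence. For $0<\delta\le\delta_0$,
\[
T_\delta\le T^*+C\delta^{\frac2{d+6}}\qquad\text{and}\qquad\limsup_{t\uparrow T_\delta}\mathcal N_k(t)=\infty.
\]
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{main}. In this proof $\Gamma$ is the whole interface in $\X$. Suppose that $\mathcal N_k$ is bounded, so that $K=\int_0^{T_\delta}\|\nabla u\|_{L^\infty(\X\setminus\Gamma(t))}dt$ is finite. The flow of each phase then changes lengths by a factor of at most $e^K$.

Let $x,x'\in\Gamma(t)$ be joined by a short segment in one phase. Their preimages under the flow of that phase are at a distance of at most $e^K|x-x'|$, so they are joined in $\Gamma(0)$ by a curve of length at most $Ce^K|x-x'|$. Its image joins $x$ to $x'$ in $\Gamma(t)$ and has length at most $Ce^{2K}|x-x'|$. For an arbitrary pair of nearby points of $\Gamma(t)$, we split the segment between them at its intersections with $\Gamma(t)$ and add the lengths. Thus the arc-chord constant stays bounded. The solution can then be continued beyond $T_\delta$, a contradiction.
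\end{proof}

\appendix
\section{Proof of the interpolation inequality}

We prove Lemma \ref{interp}. We use two standard inequalities for functions of bounded variation (see \cite{AFP} for background), where the $BV$ norm includes the $L^1$ norm:
\begin{align}
\|f\|_{L^1}^2&\le C\|f\|_{BV}\|f\|_*\qquad\text{on }M\text{ and on }\Gamma^0,\label{A1}\\
\|f\|_{L^{d/(d-1)}}&\le C\|f\|_{BV}\qquad\text{on }M.\label{A2}
\end{align}
For \eqref{A1}, mollification at a scale $\ell\le1$ gives $\|f\|_{L^1}\le C\ell\|f\|_{BV}+C\ell^{-1}\|f\|_*$, and one optimizes in $\ell$. On the double cover both inequalities are needed only for functions supported in a fixed compact set. Fix $\eta\in(0,1)$, and let $\theta>0$ be a small number depending on $\eta$.

\textbf{Part 1. The case $\cT+\cV\ge\theta$.} We may assume that $\cV>\eta\cT$, and then $\cV\ge\eta\theta/2$. By \eqref{A1} and the bound on $|\Gamma|$,
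\[
\cV\le\|\varphi\|_{L^1}\le C(m^{1/2}+m).
\]
Hence $m\ge c_\eta$, and the same inequality gives $\cV\le C_\eta m^2$. In the remaining parts we assume that $\cT+\cV<\theta$.

\textbf{Part 2. The region $|s|\ge r_0$.} Let $f=|\varphi|(2\bar s/r_0-1)_+$. By \eqref{tilt}, $\|f\|_{BV}\le C(\cT+\cV)$. For small $\theta$, inequality \eqref{A2} yields
\begin{equation}\label{A3}
\int_{\{|s|\ge r_0\}}|\varphi|\le C(\cT+\cV)^{\frac d{d-1}}\le\eta(\cT+\cV).
\end{equation}

\textbf{Part 3. The region $|s|<r_0$.} We use tubular coordinates $(y,s)\in\Gamma^0\times(-2r_0,2r_0)$. Let $n'$ be the component of $n$ orthogonal to $\nabla s$, so that $|n'|\le|n-\xi|$. Since $\chi^0$ does not depend on $y$, the measure $|D_y\varphi|$ is bounded by $C|n'|$ times the surface measure of $\Gamma$. Put $S_s=\{y:\varphi(y,s)\ne0\}$. Slicing and \eqref{tilt} give
\[
\int_{-r_0}^{r_0}|s|\operatorname{Per}(S_s)\,ds\le C\int_\Gamma\bar s\,|n-\xi|\le C\cT.
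\]
By the isoperimetric inequality on $\Gamma^0$, there is $\mu=\mu(\eta)>0$ such that $|S|\le\mu$ implies $|S|\le\eta\operatorname{Per}(S)$. Let $s_0$ be the supremum of $|s|$ over those $s\in(-r_0,r_0)$ with $|S_s|>\mu$, and $s_0=0$ if there are none. Then
\begin{equation}\label{A4}
\int_{\{|s|<r_0\}}|\varphi||s|\le C\eta\cT+Cs_0^2.
\end{equation}

To bound $s_0$, consider $h(y)=\int\zeta(s)\varphi(y,s)\,ds$. Testing $\varphi$ with $\psi(y)\zeta(s)$ divided by the Jacobian of the coordinates shows that $\|h\|_*\le Cm$. Also,
\[
|Dh|(\Gamma^0)\le C\int_\Gamma|n-\xi|\le C\cT^{1/2}.
\]
Therefore \eqref{A1} gives
\begin{equation}\label{A5}
\|h\|_{L^1}^2\le C(m^2+m\cT^{1/2}).
\end{equation}

Let $B$ be the set of $y$ whose normal segment $\{y\}\times(-2r_0,2r_0)$ contains a point of $\Gamma$ with $n\cdot\nabla s\le0$. At such a point $1-\xi\cdot n\ge1$. Hence $|B|\le C\cT\le\mu/2$ for small $\theta$. For $y\notin B$, every crossing of $\Gamma$ in the direction of increasing $s$ leaves $\Omega$, so $\chi(y,\cdot)$ is nonincreasing. If in addition $y\in S_s$ with $0<|s|<r_0$, then $\varphi(y,\cdot)$ has one sign and is nonzero between $0$ and $s$. Thus $|h(y)|\ge|s|/2$. It follows that $\|h\|_{L^1}\ge\mu s_0/4$, and \eqref{A5} yields
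\[
s_0^2\le C\mu^{-2}(m^2+m\cT^{1/2})\le\eta\cT+C_\eta m^2.
\]

Combining this with \eqref{A3} and \eqref{A4}, we obtain $\cV\le C\eta(\cT+\cV)+C_\eta m^2$, where $C$ does not depend on $\eta$. For small $\eta$ we absorb $\cV$ on the left, and then we rename $\eta$. All constants depend only on $E_0/\sigma$, $r_0$ and bounds for the geometry of $\Gamma^0$, which gives the stated uniformity. \qed

\end{document}
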